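\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{ntn}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{qst}[thm]{Question}

\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{\textnormal{(\theenumi)}}
\numberwithin{equation}{section}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\supp}{supp}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

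\begin{document}

\title{NIP Banach spaces containing no $\ell_p$ and no $c_0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We construct an infinite-dimensional Banach space whose complete continuous first order theory is NIP and which contains no isomorphic copy of $c_0$ or of any $\ell_p$.
  Thus the Krivine--Maurey theorem does not extend from stable theories to NIP theories.

  The space has a $1$-unconditional basis, and its theory is NIP even in the language of Banach lattices.
  It can be chosen super-reflexive, and indeed to satisfy the parallelogram law up to a factor arbitrarily close to one.
\end{abstract}

\maketitle

\section*{Introduction}

Tsirelson \cite{Tsirelson} discovered that an infinite-dimensional Banach space need not contain $c_0$ or any $\ell_p$.
In the formulation of Figiel and Johnson \cite{FigielJohnson}, the norm of such a space is the solution of a recursive equation.
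This raises the problem, popularised by Gowers \cite{Gowers}, of how logically simple a space without classical subspaces can be.
Model theory gives one precise answer.
By the theorem of Krivine and Maurey \cite{KrivineMaurey}, if the formula $\|x+y\|$ is stable in an infinite-dimensional Banach space, then the space contains some $\ell_p$.
In particular this holds for every space whose theory is stable.

Theories without the independence property (NIP theories) form one of the principal generalisations of stable theories.
Must a Banach space with an NIP theory contain $c_0$ or some $\ell_p$?
For a much weaker notion, NIP \emph{in a model}, the answer is known to be negative.
Odell \cite{Odell} proved that the types of Tsirelson's space are separable in the uniform metric, and Khanaki observed that the norm formula therefore admits no infinite independent sequence in that space (see \cite{Iovino} for an account).
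This concerns a single quantifier-free formula in a single model.
The passage to the complete theory, for that same formula, is discussed by Khanaki and Pillay \cite{KhanakiPillay} and by Poitevin \cite{Poitevin}.
Banach spaces whose complete theories are NIP and unstable were found recently by Lupini and by Khanaki and Poitevin (see \cite{KhanakiPoitevin}, where Lupini's result is also described).
These are renormings of Hilbert space, so they do not decide the question, which as far as we know has remained open.

In this paper we answer it negatively.
\emph{There is a super-reflexive Banach lattice whose complete theory is NIP and which contains neither $c_0$ nor any $\ell_p$} (Corollary~\ref{cor:Main}).

The space is a variant of Johnson's modified Tsirelson space \cite{Johnson}.
Its definition uses the norms obtained by cutting a vector into at most $k$ pieces, which are familiar from the study of distortion (see for example \cite{OTW}).
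Our description of types, by order data together with data from a stable structure, has the same general form as those used for Hilbert space by Lupini and in \cite{KhanakiPoitevin}.
The additional difficulty here is that the recursion defining the norm has unbounded depth.
We deal with it by never analysing the theory of the space directly.
Finitely many steps of the recursion are first order definable from the remaining ones, and the remaining ones can be made to look, with any prescribed accuracy, like an $L_1$ lattice equipped with an ordered family of weights.

In Section~\ref{sec:Spaces} we associate a Banach lattice $X_J$ to every rapidly increasing sequence $J$, and show that it has no classical subspaces.

In Section~\ref{sec:Limits} we consider ultraproducts of tails of these lattices.
We describe their types and deduce that they are NIP.

In Section~\ref{sec:Transfer} we choose the sequence $J$, taking care of one formula at a time, so that $X_J$ and its convexifications are NIP.

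We use continuous logic as presented in \cite{BBHU}, and refer to \cite{BenYaacov} for NIP in that setting.
Standard facts about bases and Banach lattices can be found in \cite{LT}.
All spaces are real.

\section{A family of Tsirelson-type lattices}
\label{sec:Spaces}

\subsection{The norms}

A seminorm $\nu$ on a vector lattice is a \emph{lattice seminorm} if $|x|\leq|y|$ implies $\nu(x)\leq\nu(y)$.

\begin{ntn}
  For a lattice seminorm $\nu$ and an integer $k\geq1$ we let
  \begin{gather*}
    \nu^{[k]}(x)=\sup\Bigl\{\sum_{i=1}^k\nu(x_i)\colon x_i\geq0,\ \sum_{i=1}^kx_i\leq|x|\Bigr\}.
  \end{gather*}
\end{ntn}

By the Riesz decomposition property $\nu^{[k]}$ is again a lattice seminorm.
It increases with $k$ and with $\nu$, and
\begin{gather*}
  \nu\leq\nu^{[k]}\leq k\nu,\qquad
  (\nu^{[k]})^{[l]}\leq\nu^{[kl]},\qquad
  (\nu_1+\nu_2)^{[k]}\leq\nu_1^{[k]}+\nu_2^{[k]}.
\end{gather*}

Call a sequence of integers $J=(J_m)_{m\geq1}$ \emph{admissible} if $J_1\geq100$ and $J_{m+1}\geq J_m^2$ for all $m$.
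We fix such a sequence throughout this section.

For $t\geq1$, the \emph{block} $\Gamma_t$ is the finite set of all tuples
\begin{gather*}
  \gamma=(r_1,\ldots,r_{t-1},i),\qquad
  r_m\in\{0,1/J_t,2/J_t,\ldots,1\},\quad i\in\{1,\ldots,J_t\}.
\end{gather*}
We write $r_m(\gamma)=r_m$ for $m<t$, and $r_m(\gamma)=0$ for $m\geq t$.
Let $\Gamma$ be the disjoint union of the blocks, enumerated one block after another.
The notations $\Gamma_{<m}$, $\Gamma_{\geq m}$ and so on have their obvious meaning.
Let $(e_\gamma)$ be the unit vectors of the lattice $c_{00}(\Gamma)$ of finitely supported functions.
We denote by $Q_t$ and $P_m$ the coordinate projections onto $\Gamma_t$ and $\Gamma_{\geq m}$, and by $R_m$ the diagonal operator $R_me_\gamma=r_m(\gamma)e_\gamma$.

\begin{dfn}
  We define lattice seminorms $\nu_m$ and $\lambda_m$ on $c_{00}(\Gamma)$ by
  \begin{align}
    \label{eq:Nu}
    \nu_m(x)&=\max\Bigl\{\|Q_mx\|_{\ell_1},\ \sup_{t>m}\lambda_{m+1}(R_mQ_tx),\ \tfrac12\sup_{n>m}\lambda_n(x)\Bigr\},\\
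    \label{eq:Lambda}
    \lambda_m(x)&=\frac1{J_m}\sum_{j=0}^{J_m-1}\nu_m^{[2^j]}(x).
  \end{align}
  More precisely, on vectors supported in $\Gamma_{\leq T}$ we set $\nu_m=\lambda_m=0$ for $m>T$ and proceed by downward induction on $m$.
  The result does not depend on $T$.
\end{dfn}

The last term of \eqref{eq:Nu} is Tsirelson's recursion.
The average in \eqref{eq:Lambda} makes $\lambda_m$ almost additive on positive vectors.
The middle term of \eqref{eq:Nu} is there for the sake of the model theory: it allows us to prescribe the sequence $(\lambda_m(e_\gamma))_m$.

\begin{lem}
  \label{lem:Estimates}
  Let $m\leq n$.
  \begin{enumerate}
  \item We have $\lambda_m(x)=\lambda_m(P_mx)$ and $\lambda_n\leq2\lambda_m$.
  \item For every integer $0\leq a\leq J_m$: $\lambda_m^{[2^a]}\leq(1+5a/J_m)\lambda_m$.
  \item We have $\lambda_m(P_nx)\leq(1+12/J_m)\lambda_n(x)$.
  \item Let $\gamma\in\Gamma_t$.
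    Then $\lambda_t(e_\gamma)=1$, $\lambda_m(e_\gamma)=0$ for $m>t$, and for $m<t$:
    \begin{gather*}
      \lambda_m(e_\gamma)=\max\bigl\{r_m(\gamma)\lambda_{m+1}(e_\gamma),\tfrac12\bigr\}.
    \end{gather*}
  \end{enumerate}
\end{lem}
\begin{proof}
  The first and last items follow from the definition by downward induction, using $\nu_m\leq\lambda_m$ and $\nu^{[k]}(e_\gamma)=\nu(e_\gamma)$.
  The first item and \eqref{eq:Nu} give
  \begin{gather*}
    \nu_m(x)\leq\|Q_mx\|_{\ell_1}+\lambda_{m+1}(x).
  \end{gather*}

  We prove the second item on vectors supported in $\Gamma_{\leq T}$, by downward induction on $m$.
  It is trivial for $m>T$.
  Assume it for $m+1$ and apply it with $a=2J_m$.
  Since $J_{m+1}\geq J_m^2$, we obtain for all $k\leq2^{2J_m}$:
  \begin{gather}
    \label{eq:Step}
    \nu_m^{[k]}(x)\leq\|Q_mx\|_{\ell_1}+(1+10/J_m)\lambda_{m+1}(x)\leq5\nu_m(x)\leq5\lambda_m(x).
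  \end{gather}
  Therefore, for $a\leq J_m$:
  \begin{gather*}
    \lambda_m^{[2^a]}
    \leq\frac1{J_m}\sum_{j=0}^{J_m-1}\nu_m^{[2^{j+a}]}
    \leq\lambda_m+\frac1{J_m}\sum_{j=J_m}^{J_m+a-1}\nu_m^{[2^j]}
    \leq(1+5a/J_m)\lambda_m.
  \end{gather*}

  It also follows from \eqref{eq:Step} that $\lambda_m(x)\leq(1+10/J_m)\lambda_{m+1}(x)$ whenever $Q_mx=0$.
  Since $\prod_{i\geq m}(1+10/J_i)\leq\exp(11/J_m)\leq1+12/J_m$, we get the third item.
\end{proof}

\begin{dfn}
  The Banach lattice $X=X_J$ is the completion of $c_{00}(\Gamma)$ in the norm $\|x\|=\lambda_1(x)$.
  For $1\leq p<\infty$, its \emph{$p$-convexification} $X^{(p)}$ consists of all $x\in\bR^\Gamma$ such that $|x|^p\in X$, with the norm $\bigl\||x|^p\bigr\|^{1/p}$.
\end{dfn}

The vectors $e_\gamma$ form a $1$-unconditional basis of each of these spaces, and $\frac12\leq\|e_\gamma\|\leq1$.
All the seminorms appearing above are continuous, so \eqref{eq:Nu}, \eqref{eq:Lambda} and Lemma~\ref{lem:Estimates} remain valid on $X$.

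\subsection{Subspaces}

\begin{lem}
  \label{lem:Asymptotic}
  For every $k$ there is $m$ such that for all $y_1,\ldots,y_k\in P_mX$:
  \begin{gather*}
    \sum_i\|y_i\|\leq4\Bigl\|\sum_i|y_i|\Bigr\|.
  \end{gather*}
\end{lem}
\begin{proof}
  Choose $a$ and $m$ such that $2^a\geq k$ and $J_m\geq10a$, and let $y=\sum|y_i|$.
  By Lemma~\ref{lem:Estimates},
  $\sum\|y_i\|\leq\frac43\sum\lambda_m(y_i)\leq2\lambda_m(y)\leq4\|y\|$.
\end{proof}

\begin{lem}
  \label{lem:Convex}
  Every normalised block sequence $(y_n)$ in $X$ has convex combinations of arbitrarily small norm.
\end{lem}
\begin{proof}
  We work in the compact space $[0,1]^\Gamma$, whose members we view as functionals on $c_{00}(\Gamma)$.
  Let $\cB_m$ consist of those $w$ which are supported in a single block $\Gamma_t$, $t\geq m$, and satisfy $\langle w,|x|\rangle\leq\nu_m(x)$ for all $x$.
  This is a closed set containing $0$.
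  Each seminorm occurring in the first two terms of \eqref{eq:Nu} depends on a single block, so
  \begin{gather*}
    \nu_m(x)=\max\Bigl\{\sup_{w\in\cB_m}\langle w,|x|\rangle,\ \tfrac12\sup_{n>m}\lambda_n(x)\Bigr\}.
  \end{gather*}
  Let $(\cK_m^0)_{m\geq1}$ be the smallest family of sets such that $\cK_m^0$ contains
  \begin{gather}
    \label{eq:Average}
    \frac1{J_m}\sum_{j=0}^{J_m-1}\max_{1\leq i\leq2^j}w_{ij}
  \end{gather}
  whenever all the $w_{ij}$ belong to $\cB_m\cup\bigcup_{n>m}\frac12\cK_n^0$.
  Let $\cK_m$ be the closure of $\cK_m^0$ and let $\cK=\bigcup_m\cK_m$.
  Members of $\cK_m$ are supported in $\Gamma_{\geq m}$, and downward induction gives $\lambda_m(x)=\sup_{w\in\cK_m}\langle w,|x|\rangle$ for $x\in c_{00}(\Gamma)$.

  Since the sets $\cK_n$ converge to $\{0\}$, the set $\cN_m=\cB_m\cup\bigcup_{n>m}\frac12\cK_n$ is compact.
  The operation \eqref{eq:Average} is continuous, so every member of $\cK_m$ has that form, with $w_{ij}\in\cN_m$.
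  Thus every $w\in\cK$ is bounded, outside a finite subset of $\Gamma$, by half the maximum of finitely many members of $\cK$.
  Iterating, for every $d$ we find $w_1,\ldots,w_k\in\cK$ such that $w\leq2^{-d}\max_iw_i$ outside a finite set.

  Split $|y_n|$ into disjoint pieces $y_{n,1},\ldots,y_{n,k}$, according to which $w_i$ attains the maximum.
  For $n$ large enough, Lemma~\ref{lem:Asymptotic} yields
  \begin{gather*}
    \langle w,|y_n|\rangle
    \leq2^{-d}\sum_i\langle w_i,y_{n,i}\rangle
    \leq2^{1-d}\sum_i\|y_{n,i}\|\leq2^{3-d}.
  \end{gather*}
  Hence the continuous functions $w\mapsto\langle w,|y_n|\rangle$ tend to zero pointwise on $\cK_1$.
  They are bounded by $1$, so they tend to zero weakly in $C(\cK_1)$.
  By Mazur's theorem they have convex combinations of arbitrarily small supremum, and that supremum is the norm of the corresponding combination of the $y_n$.
\end{proof}

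\begin{prp}
  \label{prp:NoClassical}
  For $1\leq p<\infty$, the space $X^{(p)}$ is reflexive and contains no isomorphic copy of $c_0$ or of $\ell_q$, $1\leq q<\infty$.
\end{prp}
\begin{proof}
  If it contained one, then by the Bessaga--Pe{\l}czy\'nski principle some normalised block sequence $(y_n)$ would be equivalent to the unit vector basis of $c_0$ or of $\ell_q$.
  The vectors $z_n=|y_n|^p$ form a normalised block sequence in $X$.
  By Lemma~\ref{lem:Asymptotic}, a sum of $k$ sufficiently late vectors $y_n$ has norm between $(k/4)^{1/p}$ and $k^{1/p}$.
  So $(y_n)$ can only be equivalent to the basis of $\ell_p$.
  But then $(z_n)$ is equivalent to the basis of $\ell_1$, contrary to Lemma~\ref{lem:Convex}.
  Reflexivity follows by James's theorem on unconditional bases.
\end{proof}

\section{Limits of tails}
\label{sec:Limits}

\subsection{Definitions and basic properties}

\begin{conv}
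  A \emph{lattice term} is built from variables using $+$, $\vee$, $\wedge$ and multiplication by rationals.
  We view a Banach lattice as a metric structure on its unit ball, with a predicate $\|\tau(\bar x)\|$ for each lattice term $\tau$.
  Up to rescaling this is the usual many-sorted presentation, and the underlying Banach space is a reduct.
  Formulae take values in bounded intervals of $\bR$.
\end{conv}

Let $r<s$.
A formula $\varphi(\bar x,\bar y)$ is said to \emph{$(r,s)$-shatter} a finite set $A$ of tuples if for every $A_0\subseteq A$ there is $\bar b$ such that $\varphi(\bar a,\bar b)\leq r$ for $\bar a\in A_0$ and $\varphi(\bar a,\bar b)\geq s$ for $\bar a\in A\smallsetminus A_0$.
A structure, or its complete theory, is \emph{NIP} if for all $\varphi$ and $r<s$ the sizes of such sets are bounded.
This property depends only on the theory, and passes to reducts.
It suffices to check it for rational $r,s$ and a uniformly dense set of formulae.

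For the rest of this section we fix an integer $N\geq1$.
The language $\cL_N$ has three sorts.
The \emph{index sort} is discrete, and carries an order, a constant $o$ and a successor function.
The \emph{real sort} is the interval $[-1,1]$, with the identity function as a predicate.
The \emph{vector sort} is the unit ball of a Banach lattice.
\emph{Vector terms} are built like lattice terms, allowing in addition the symbols $R_i$, for $1\leq i<N$, and $P_m$, for $m$ an index term.
For each index term $m$ and vector term $\tau$ there is a predicate $\Lambda(m,\tau)$.

\begin{dfn}
  \begin{enumerate}
  \item Let $J$ be admissible.
    The \emph{tail} $\cT_N(J)$ is the $\cL_N$-structure whose index sort is $\{N,N+1,\ldots\}$, with $o=N$, whose vector sort is the unit ball of $(P_NX_J,\lambda_N)$, and in which $\Lambda(m,x)=\lambda_m(x)$.
  \item A \emph{limit of tails} is an ultraproduct of tails $\cT_N(J^k)$, $k\in\bN$, along a non-principal ultrafilter, where $J^k_N\to\infty$.
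  \end{enumerate}
\end{dfn}

Since $P_m$ and $R_i$ are contractions and $\lambda_m\leq2\lambda_N$ for $m\geq N$, the predicates have bounds and Lipschitz constants which do not depend on $J$.
So the definition makes sense.

Let us fix a limit of tails $\cM$.
It is $\aleph_1$-saturated.
Its index sort $I$ is elementarily equivalent to $(\bN,<)$.
Its vector sort is the unit ball of a Banach lattice $E$, whose norm is $\|x\|=\Lambda(o,x)$.

By Lemma~\ref{lem:Estimates}(ii), with $a=1$, each $\Lambda(m,\cdot)$ is additive on positive vectors.
By Kakutani's theorem we may therefore write $E=L_1(\mu)$, where $\mu$ is a direct sum of finite measures, and
\begin{gather*}
  \Lambda(m,x)=\int w_m|x|\,d\mu
\end{gather*}
for some $0\leq w_m\in L_\infty(\mu)$, with $w_o=1$.
Let $W_m$ denote multiplication by $w_m$.
The operators $R_i$ and $P_m$ lie between zero and the identity, so they are multiplication operators as well, and $P_m$ is multiplication by an indicator function $p_m$.

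Let $m\leq n$.
By Lemma~\ref{lem:Estimates}(i) and (iii), at almost every point:
\begin{gather}
  \label{eq:Profile}
  \text{either}\quad p_n=w_n=0,\qquad\text{or}\quad p_n=1\ \text{ and }\ 1\leq w_m\leq w_n\leq2.
\end{gather}
In particular $p_n$ is the indicator of $\{w_n>0\}$.
Informally, at each point the weight starts at $1$, increases to at most $2$, and then drops to zero for good.
Considering separately the points where the last weight vanishes, we obtain for $l\leq m\leq n$:
\begin{gather}
  \label{eq:Between}
  |w_m-w_l|\leq w_l,\qquad|w_m-w_l|\leq|w_n-w_l|,\\
  \label{eq:Variation}
  |w_m-w_l|\leq(w_m-4p_m)-(w_l-4p_l).
\end{gather}

An \emph{atom} of $E$ is a non-zero positive vector which is not a sum of two disjoint non-zero positive vectors.
For $0<x$ in the unit ball, this is expressed by the condition $\sup_y\min(\|x\wedge y^+\|,\|x\wedge y^-\|)=0$.
The operators $W_m$ are not in the language, but for $x\geq0$ and rational $c$:
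\begin{gather}
  \label{eq:DefW}
  \|W_mx-cx\|=\sup_{0\leq z\leq x}\bigl(\Lambda(m,z)-c\|z\|-\Lambda(m,x-z)+c\|x-z\|\bigr).
\end{gather}
Writing $z=x\wedge|y|$, we see that this is a formula in $m$ and $x$.

The next lemma says that \eqref{eq:Profile} is the only constraint on the weights.

\begin{lem}
  \label{lem:Rich}
  Let $o=d_0<\cdots<d_q$ in $I$, and let $0\leq s\leq q$.
  Let $1=c_0\leq\cdots\leq c_s\leq2$, let $c_j=0$ for $j>s$, and let $\rho_i\in[0,1]$ for $1\leq i<N$.
  Then there are infinitely many pairwise disjoint atoms $e$ of norm one such that $W_{d_j}e=c_je$ and $R_ie=\rho_ie$ for all $j$ and $i$.
\end{lem}
\begin{proof}
  We work in a factor of the ultraproduct, keeping the same names for representatives of the $d_j$.
  Let $t=d_s$.
  Choose $\gamma\in\Gamma_t$ such that $r_i(\gamma)$ is within $1/J_t$ of $\rho_i$ for $i<N$, such that $r_{d_j-1}(\gamma)$ is within $1/J_t$ of $c_{j-1}/c_j$ for $1\leq j\leq s$, and such that $r_m(\gamma)=1$ for all other $m<t$.
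  The last coordinate of $\gamma$ is free, so there are at least $J_t\geq J_N$ choices.

  Since $c_j/c_s\geq\frac12$ for $j\leq s$, Lemma~\ref{lem:Estimates}(iv) shows that $\lambda_{d_j}(e_\gamma)$ is within $s/J_t$ of $c_j/c_s$ for all $j\leq q$.
  As $J_N\to\infty$ along the factors, the vectors $c_se_\gamma$ yield the required atoms.
\end{proof}

We also need to know that a single vector only sees a small part of $I$.

\begin{dfn}
  Let $x\in E$ and $\varepsilon>0$.
  A finite set $D=\{o=d_0<\cdots<d_q\}\subseteq I$ is an \emph{$\varepsilon$-mesh} for $x$ if $\|W_{d_q}x\|\leq\varepsilon$ and
  $\|W_{d_{j+1}-1}x-W_{d_j}x\|\leq\varepsilon$ for all $j<q$.
\end{dfn}

Let $\lfloor m\rfloor_D$ denote the greatest member of $D$ which is at most $m$.
By \eqref{eq:Between}, an $\varepsilon$-mesh for $x$ satisfies
\begin{gather}
  \label{eq:Mesh}
  \|W_mx-W_{\lfloor m\rfloor_D}x\|\leq\varepsilon\qquad\text{for all }m\in I.
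\end{gather}
It follows that every finite superset of $D$ is a $2\varepsilon$-mesh for $x$.
Moreover, $D$ is an $n\varepsilon$-mesh for every $y$ such that $|y|\leq n|x|$, and an $(\varepsilon+4\|x-y\|)$-mesh for an arbitrary $y$.

\begin{lem}
  \label{lem:Mesh}
  Every $x\in E$ admits an $\varepsilon$-mesh, for every $\varepsilon>0$.
\end{lem}
\begin{proof}
  The function $h(m)=\Lambda(m,x)-4\|P_mx\|$ is bounded.
  By \eqref{eq:Variation}, $\|W_mx-W_lx\|\leq h(m)-h(l)$ for $l\leq m$.
  Represent $x$ by finitely supported vectors $x_k$, and let $h_k$ be the corresponding function in the $k$th factor.
  Let $d^k_0=N$, and let $d^k_{j+1}$ be the least $m>d^k_j$ such that $h_k(m)>h_k(d^k_j)+\varepsilon$ or $P_mx_k=0$.

  This defines $o=d_0<d_1<\cdots$ in $I$.
  For each $j$ we have $h(d_{j+1}-1)\leq h(d_j)+\varepsilon$, and either $h(d_{j+1})\geq h(d_j)+\varepsilon$ or $P_{d_{j+1}}x=0$.
  Since $h$ is bounded, $P_{d_q}x=0$ for some $q$, and $\{d_0,\ldots,d_q\}$ is as desired.
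\end{proof}

\subsection{Types}

We shall use the classical description of sublattices of $L_1$ (see \cite{Lacey,BBH}).

\begin{fct}
  \label{fct:Sublattice}
  Let $F\subseteq L_1(\mu)$ be a separable closed vector sublattice.
  Then $F$ has a weak unit, namely some $0\leq u\in F$ whose support $S$ contains that of every member of $F$.
  For any such $u$, the sets $A\subseteq S$ with $1_Au\in F$ form a $\sigma$-algebra $\Sigma$, and $F=u\cdot L_1(S,\Sigma,u\mu)$.
  The isometric lattice embeddings $f\colon F\to L_1(\mu)$ with $f(u)=u'$ are those induced by measure-preserving embeddings of the measure algebra of $(S,\Sigma,u\mu)$ in that of $(\supp u',u'\mu)$.

  In particular, let $w,w'\in L_\infty(\mu)$ and let $\chi$ be a bounded Borel function.
  If $wu\in F$ then $\chi(w)F\subseteq F$.
  If in addition $f(wu)=w'f(u)$, then $f(\chi(w)x)=\chi(w')f(x)$ for all $x\in F$.
\end{fct}

We always take weak units of norm at most one.

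\begin{dfn}
  A \emph{closed pair} $(F,C)$ consists of a separable closed vector sublattice $F\subseteq E$ and a countable set $C\subseteq I$, such that:
  \begin{enumerate}
  \item The set $C$ contains $o$, and is closed under successor and under predecessor (where defined).
  \item The lattice $F$ is invariant under all the $R_i$, and under $W_m$ for $m\in C$.
  \item Every atom of $E$ which is not disjoint from $F$ belongs to $F$.
  \item For all $x\in F$ and $\varepsilon>0$, the set $C$ contains an $\varepsilon$-mesh for $x$.
  \end{enumerate}
  An \emph{isomorphism} $(f,g)\colon(F,C)\to(F',C')$ consists of a lattice isometry $f$ of $F$ onto $F'$ and an order isomorphism $g$ of $C$ onto $C'$, such that $fR_i=R_if$, such that $fW_m=W_{g(m)}f$ for $m\in C$, and such that $f(x)$ is an atom of $E$ if and only if $x$ is.
\end{dfn}

Such a map $g$ respects $o$ and the successor function.
By quantifier elimination for $(\bN,<)$ with zero and successor, it is elementary for the order $I$.

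A vector meets only countably many atoms, up to scalar multiples.
Using this, Lemma~\ref{lem:Mesh}, and a closing-off argument of length $\omega$, we see that any separable subset of $E$ and any countable subset of $I$ are contained in a closed pair.

\begin{lem}
  \label{lem:Cuts}
  Let $(F,C)$ be a closed pair.
  \begin{enumerate}
  \item The lattice $F$ is invariant under $W_m$ for all $m\in I$.
  \item Let $(f,g)$ be an isomorphism defined on $(F,C)$, and let $\tilde g$ be a strictly increasing partial map of $I$ which extends $g$.
    Then $fW_m=W_{\tilde g(m)}f$ for every $m$ in the domain of $\tilde g$.
  \item Every partial elementary map of $\cM$ defined on $C$ and on a dense subset of the unit ball of $F$ extends to an isomorphism of $(F,C)$ with a closed pair.
  \end{enumerate}
\end{lem}
\begin{proof}
  The first item follows from \eqref{eq:Mesh}.
  For the second, let $D\subseteq C$ be an $\varepsilon$-mesh for $x\in F$.
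  By the definition of a mesh, $g(D)$ is an $\varepsilon$-mesh for $f(x)$.
  Also, $g(\lfloor m\rfloor_D)=\lfloor\tilde g(m)\rfloor_{g(D)}$.
  By \eqref{eq:Mesh}, $\|fW_mx-W_{\tilde g(m)}fx\|\leq2\varepsilon$, and $\varepsilon$ is arbitrary.

  In the third item, the map extends to a pair $(f,g)$ which is elementary on $C$ and on the whole unit ball of $F$.
  Thus $f$ is a lattice isometry which commutes with the $R_i$ and respects atoms in both directions.
  Let $u$ be a weak unit of $F$ and let $m\in C$.
  By Fact~\ref{fct:Sublattice} we can approximate $W_mu$ by finite sums $\sum c_ju_j$, where the $c_j$ are rational and $u=\sum u_j$ is a disjoint decomposition in $F$.
  By \eqref{eq:DefW}:
  \begin{gather}
    \label{eq:Simple}
    \begin{aligned}
      \Bigl\|W_{g(m)}f(u)-\sum c_jf(u_j)\Bigr\|
      &=\sum\|W_{g(m)}f(u_j)-c_jf(u_j)\|\\
      &=\sum\|W_mu_j-c_ju_j\|=\Bigl\|W_mu-\sum c_ju_j\Bigr\|.
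    \end{aligned}
  \end{gather}
  Hence $fW_mu=W_{g(m)}fu$, and $fW_m=W_{g(m)}f$ by Fact~\ref{fct:Sublattice}.
  It follows that the image satisfies conditions (i), (ii) and (iv) of a closed pair.
  If an atom violated (iii) for the image, then by saturation we could pull its type back to an atom violating (iii) for $F$.
\end{proof}

\begin{prp}
  \label{prp:Elementary}
  Every isomorphism of closed pairs, together with the identity on the real sort, is a partial elementary map of $\cM$.
\end{prp}
\begin{proof}
  By Fact~\ref{fct:Sublattice} an isomorphism satisfies $fP_m=P_{g(m)}f$.
  Since $\Lambda(m,x)=\|W_mx\|$, it preserves atomic formulae.
  By the usual back-and-forth argument, it is enough to extend a given isomorphism $(f,g)\colon(F,C)\to(F',C')$ to a given larger closed pair $(F_1,C_1)$.

  By saturation, extend $g$ to a map $C_1\to I$ which is elementary for the order.
  By Lemma~\ref{lem:Cuts}(ii), $fW_m=W_{g(m)}f$ on $F$ for all $m\in C_1$.
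  Let $u$ be a weak unit of $F$, let $u'=f(u)$, and let $S$, $S'$ be their supports.
  Since $1_Sy=\lim_ny\wedge nu$ for $y\geq0$, we have $F_1=G\oplus H$, where $G=1_SF_1$ and $H=(1-1_S)F_1$.
  Both are invariant under all our multiplication operators, and we treat them separately.

  In both cases we use the following terminology.
  Given $v\geq0$ and a countable algebra $\cA$ of measurable subsets of $\supp v$, a \emph{copy} of $(\cA,v)$ is a family of positive vectors $(x_A)_{A\in\cA}$ such that
  \begin{gather*}
    x_{A\cup B}=x_A\vee x_B,\qquad x_{A\cap B}=x_A\wedge x_B,\qquad\|x_A\|=\|1_Av\|.
  \end{gather*}
  The map $1_Av\mapsto x_A$ then extends to a lattice isometry between the closed spans.

  \emph{The lattice $G$.}
  Let $\Sigma\subseteq\Sigma_1$ be the $\sigma$-algebras on $S$ associated to $F\subseteq G$.
  Let $S_0\subseteq S$ and $S_0'\subseteq S'$ be the parts on which $\mu$ is atomless.
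  By condition (iii), all measurable subsets of $S\smallsetminus S_0$ belong to $\Sigma$, and $f(1_{S_0}u)=1_{S_0'}u'$.
  So we only need to extend $f$ on $S_0$.

  Choose a countable algebra $\cA$ generating the restriction of $\Sigma_1$ to $S_0$ (modulo null sets), such that $\cA\cap\Sigma$ generates the restriction of $\Sigma$.
  We seek a copy of $(\cA,1_{S_0}u)$ such that $x_A=f(1_Au)$ for $A\in\cA\cap\Sigma$.
  For a finite subalgebra this only requires splitting finitely many subsets of $S_0'$ into pieces of prescribed measures, which is possible since $S_0'$ is atomless.
  By saturation a copy exists.

  This extends $f$ to $G$, with image supported in $S'$.
  Since $u$ is a weak unit of $G$, Fact~\ref{fct:Sublattice} shows that $f$ still satisfies the commutation relations with the $R_i$ and with $W_m$, $m\in C_1$.
  The atoms of $E$ which meet $G$ or $f(G)$ already belong to $F$ or $F'$, respectively.

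  \emph{The lattice $H$.}
  Let $v$ be a weak unit of $H$.
  Let $A_0$ be the atomless part of $\supp v$, and let $A_1,A_2,\ldots$ be the atoms of $\mu$ in $\supp v$.
  Choose a countable algebra $\cA$ of measurable subsets of $\supp v$ which contains generators for the $\sigma$-algebra of $H$, all the $A_j$, and for every $n$ a partition of $A_0$ into $n$ sets of equal $v\mu$-measure.
  We seek a copy of $(\cA,v)$ such that:
  \begin{itemize}
  \item[(a)] Each $x_A$ is disjoint from $u'$.
  \item[(b)] For $j\geq1$, the vector $x_{A_j}$ is an atom.
  \item[(c)] Let $(V,V')$ be one of the pairs $(R_i,R_i)$, or $(W_m,W_{g(m)})$ with $m\in C_1$.
    Then $\|V'x_A-cx_A\|=\|V1_Av-c1_Av\|$ for all $A\in\cA$ and rational $c$.
  \end{itemize}
  By \eqref{eq:DefW} these requirements form a partial type in countably many variables over a countable set.

  Consider a finite part of it.
  It involves a finite subalgebra of $\cA$ and a finite set $D\subseteq C_1$, which we may assume contains $o$.
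  Given $\eta>0$, refine the partition generating this subalgebra into finitely many non-null measurable cells $B$, on each of which the functions defining the $R_i$, and the $w_m$ for $m\in D$, oscillate by at most $\eta$.
  In each cell choose a point at which \eqref{eq:Profile} holds for all indices from $D$.
  By Lemma~\ref{lem:Rich}, applied to $g(D)$, there is an atom $e_B$ of norm one on which each relevant $V'$ acts by the value of $V$ at that point.
  There are infinitely many disjoint choices for each $e_B$, so we may take the $e_B$ pairwise disjoint and such that $\sum_B\|e_B\wedge u'\|\leq\eta$.
  Let
  \begin{gather*}
    x_A=\sum_{B\subseteq A}\|1_Bv\|\,e_B.
  \end{gather*}
  This is a copy of the finite subalgebra.
  It satisfies (b), since an atom of $\mu$ cannot be split, and it satisfies (a) and (c) up to $\eta$.
  By saturation the entire partial type is realised.

  We obtain a lattice isometry, whose restriction to $H$ we also call $f$.
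  By (c) and the computation \eqref{eq:Simple} we have $fVv=V'fv$, so $fV=V'f$ on $H$.
  Now $f(v)=\sum_{j\geq0}x_{A_j}$.
  For every $n$, the vector $x_{A_0}$ is a sum of disjoint vectors of norm at most $1/n$, so it meets no atom.
  Therefore the atoms of $E$ which meet $f(H)$ are exactly the positive multiples of the $x_{A_j}$, $j\geq1$.
  These are the images of the atoms of $E$ which meet $H$, all of which belong to $H$.

  By (a), $f(G)$ and $f(H)$ are disjoint, so we have defined a lattice isometry on $F_1$.
  The commutation relations imply that $g$ sends meshes to meshes.
  Thus $(f(F_1),g(C_1))$ is a closed pair and $(f,g)$ is the required extension.
\end{proof}

\subsection{The independence property}

Given closed pairs $(F_1,C_1)$ and $(F_2,C_2)$, their \emph{join} consists of the closed vector sublattice generated by $F_1\cup F_2$ and of the set $C_1\cup C_2$.

\begin{lem}
  \label{lem:Join}
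  The join $(F,C)$ of two closed pairs $(F_j,C_j)$, $j=1,2$, is a closed pair.

  Moreover, let $f\colon F\to E$ be an isometric lattice embedding and let $g\colon C\to I$ be strictly increasing.
  If $(f,g)$ restricts to an isomorphism of each $(F_j,C_j)$ with a closed pair, then it is an isomorphism of $(F,C)$ with a closed pair.
\end{lem}
\begin{proof}
  Let $u_j$ be a weak unit of $F_j$, so $u=u_1+u_2$ is one of $F$.
  By Lemma~\ref{lem:Cuts}(i), the vectors $W_mu$ and $R_iu$ belong to $F$, so $F$ is invariant by Fact~\ref{fct:Sublattice}.
  An atom which meets $u$ meets $u_1$ or $u_2$, and therefore belongs to $F_1$ or $F_2$.
  The union of $\varepsilon$-meshes for $u_1$ and for $u_2$ is a $4\varepsilon$-mesh for $u$.
  Since the vectors bounded by a multiple of $u$ are dense in $F$, condition (iv) follows.

  For the moreover part, the image of $(F,C)$ is the join of the two images, and is therefore closed.
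  For $m\in C$, Lemma~\ref{lem:Cuts}(ii) gives $fW_mu_j=W_{g(m)}fu_j$ for both values of $j$.
  Adding these and using Fact~\ref{fct:Sublattice}, we get $fW_m=W_{g(m)}f$ on $F$, and likewise $fR_i=R_if$.
  Atoms are respected since, on either side, they all belong to one of the two given lattices.
\end{proof}

\begin{thm}
  \label{thm:LimitNIP}
  Every limit of tails is NIP.
\end{thm}
\begin{proof}
  Assume that some formula $\varphi$ does $(r,s)$-shatter arbitrarily large finite sets in $\cM$.
  By Ramsey's theorem and saturation there is an indiscernible sequence of tuples $(a_i)_{i<\omega}$ all of whose finite subsets are $(r,s)$-shattered.

  Say that a countable tuple \emph{presents} a closed pair $(F,C)$ if its index coordinates enumerate $C$ and its vector coordinates are dense in the unit ball of $F$.
  It may have real coordinates as well.
  Extend $a_0$ to a tuple $\hat a_0$ presenting a closed pair, and extend each $a_i$ to a tuple $\hat a_i$ of the same type as $\hat a_0$.
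  Applying Ramsey's theorem and saturation again, we may assume that $(\hat a_i)$ is indiscernible.
  Choose $b$ such that $\varphi(a_i,b)\leq r$ for even $i$ and $\varphi(a_i,b)\geq s$ for odd $i$.
  Extend it to a tuple $\hat b$ presenting a closed pair.

  Linear orders are NIP, so every formula of the order, applied to index coordinates of $\hat a_i\hat b$, has an eventually constant truth value.
  Next, embed $E$ in an atomless $L_1$ lattice.
  The theory of such lattices eliminates quantifiers and is stable \cite{BBH,BBHU}.
  The vector parts of the $\hat a_i$ are therefore indiscernible there, and $\|\tau(\hat a_i,\hat b)\|$ converges for every lattice term $\tau$.

  Let $\hat a$ and $\hat a'$ realise cluster points of the sequences $\tp(\hat a_{2i}/\hat b)$ and $\tp(\hat a_{2i+1}/\hat b)$, respectively.
  Their subtuples corresponding to the $a_i$ satisfy $\varphi(a,b)\leq r$ and $\varphi(a',b)\geq s$.
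  Both $\hat a$ and $\hat a'$ have the type of $\hat a_0$, so by Lemma~\ref{lem:Cuts}(iii) they present closed pairs, and $\hat a\mapsto\hat a'$ induces an isomorphism.
  By the previous paragraph, $\hat a\hat b\mapsto\hat a'\hat b$ induces a strictly increasing map on the index coordinates and a lattice isometry on the generated sublattices.
  By Lemma~\ref{lem:Join} it induces an isomorphism of closed pairs.
  Proposition~\ref{prp:Elementary} now gives $\varphi(a,b)=\varphi(a',b)$, a contradiction.
\end{proof}

\section{From the tails to the whole space}
\label{sec:Transfer}

\subsection{Translating formulae}

Call a formula in the language of Banach lattices \emph{basic} if it is built from the predicates $\|\tau\|$ using rational affine combinations, $\max$, and suprema over the unit ball.
The basic formulae form a countable, uniformly dense set.
A basic formula makes sense for arbitrary values of its free variables, not only those in the unit ball.
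It is then Lipschitz, with a constant which depends only on the formula.

Fix $N$ and an initial segment $J_1,\ldots,J_{N-1}$ of an admissible sequence.
This determines the finite set $\Gamma_{<N}$.
Let $J$ be any admissible sequence which extends this segment.
For $h\in[-1,1]^{\Gamma_{<N}}$ and $y$ in the vector sort of $\cT_N(J)$, let $[h,y]=2(h+y)\in X_J$.
Since $\|e_\gamma\|\geq\frac12$ and $\lambda_N\leq2\lambda_1$, every member of the unit ball of $X_J$ has this form.

\begin{lem}
  \label{lem:Translate}
  For every basic formula $\varphi(x_1,\ldots,x_n)$ there is an $\cL_N$-formula $\varphi^*$, depending only on $\varphi$, $N$ and $J_1,\ldots,J_{N-1}$, such that for every $J$ as above:
  \begin{gather*}
    \varphi^{X_J}\bigl([h_1,y_1],\ldots,[h_n,y_n]\bigr)
    =(\varphi^*)^{\cT_N(J)}(h_1,y_1,\ldots,h_n,y_n).
  \end{gather*}
\end{lem}
\begin{proof}
  In this proof, a quantity is \emph{expressible} if it is given by one and the same $\cL_N$-formula for all $J$ extending our segment.
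  An \emph{expression} is a sum $\xi=\sum_{\gamma\in\Gamma_{<N}}\theta_\gamma e_\gamma+\tau$, where the $\theta_\gamma$ are continuous functions of finitely many real variables and $\tau$ is a vector term.
  Its values lie in $X_J$.
  Expressions are closed under the lattice operations, under $R_m$ and $Q_m$ for $m<N$, and under $Q_t=P_t-P_{t+1}$ for an index variable $t$.
  For each expression there is an integer $K$, independent of $J$, which bounds all the $|\theta_\gamma|$ as well as $\lambda_N(\tau)$.

  We claim that $\lambda_m(\xi)$ and $\sup_{l\geq m}\lambda_l(\xi)$ are expressible for all $m\leq N$ and all expressions $\xi$.
  For $m=N$ they are $\Lambda(o,\tau)$ and $\sup_l\Lambda(l,\tau)$.
  Assume the claim for $m+1$.
  Then $\nu_m(\xi)$ is expressible by \eqref{eq:Nu}, where the supremum over $t$ is a finite maximum over $m<t<N$ together with a quantifier over the index sort.
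  Next,
  \begin{gather*}
    \nu_m^{[k]}(\xi)=\sup_{h_1,y_1,\ldots,h_k,y_k}\ \sum_{i=1}^k\nu_m(\xi_i),
    \qquad
    \xi_i=K|h_i+y_i|\wedge\Bigl(|\xi|-\sum_{j<i}\xi_j\Bigr),
  \end{gather*}
  where the $h_i,y_i$ are new variables.
  Indeed, $(\xi_1,\ldots,\xi_k)$ ranges exactly over the positive tuples whose sum is at most $|\xi|$.
  So $\lambda_m(\xi)$ is expressible by \eqref{eq:Lambda}, and the claim follows.

  The case $m=1$ proves the lemma for atomic formulae, and connectives present no difficulty.
  Finally, if $\psi$ is $L$-Lipschitz in $x$ then
  \begin{gather*}
    \sup_{\|x\|\leq1}\psi(x)=\sup_{h,y}\Bigl(\psi([h,y])-L\max\bigl\{\|[h,y]\|-1,0\bigr\}\Bigr),
  \end{gather*}
  which takes care of quantifiers.
\end{proof}

\subsection{The choice of parameters}

The complexity of $\varphi^*$ grows with $J_1,\ldots,J_{N-1}$.
On the other hand, the resemblance between $\cT_N(J)$ and a limit of tails is governed by $J_N$, which we are free to choose afterwards.

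\begin{lem}
  \label{lem:OneFormula}
  Let $J_1,\ldots,J_{N-1}$ be as above, let $\varphi(\bar x,\bar y)$ be a basic formula and let $r<s$.
  Then there is $K$ such that, for every admissible $J$ which extends this segment and satisfies $J_N\geq K$, the formula $\varphi$ does not $(r,s)$-shatter any set of size $K$ in $X_J$.
\end{lem}
\begin{proof}
  If not, choose a counterexample $J^K$ for each $K$.
  By Lemma~\ref{lem:Translate}, one fixed formula $\varphi^*$ then $(r,s)$-shatters a set of size $K$ in $\cT_N(J^K)$, for every $K$.
  A non-principal ultraproduct of these structures is a limit of tails in which $\varphi^*$ does $(r,s)$-shatter arbitrarily large finite sets.
  This contradicts Theorem~\ref{thm:LimitNIP}.
\end{proof}

\begin{thm}
  \label{thm:Main}
  There are admissible sequences $J$, with $J_1$ as large as we wish, such that for every $1\leq p<\infty$ the complete theory of the Banach lattice $X_J^{(p)}$ is NIP.
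\end{thm}
\begin{proof}
  Enumerate as $(\varphi_N,r_N,s_N)$, $N\geq1$, all the triples consisting of a basic formula with a partition of its variables and of two rationals $r_N<s_N$.
  Having chosen $J_1,\ldots,J_{N-1}$, let $K_N$ be given by Lemma~\ref{lem:OneFormula} for the $N$th triple, and choose any $J_N\geq K_N$ which is large enough for admissibility.
  In the resulting lattice $X_J$, the formula $\varphi_N$ does not $(r_N,s_N)$-shatter any set of size $K_N$.
  Thus $X_J$ is NIP.

  Now let $p>1$, and let $\sigma(t)=\operatorname{sign}(t)|t|^{1/p}$.
  Applied coordinate-wise, $\sigma$ is a bijection of the unit ball of $X_J$ with that of $X_J^{(p)}$.
  Given a lattice term $\tau$, the function
  \begin{gather*}
    \Phi(t_1,\ldots,t_n)=\bigl|\tau(\sigma(t_1),\ldots,\sigma(t_n))\bigr|^p
  \end{gather*}
  is continuous and positively homogeneous of degree one on $\bR^n$.
  By the lattice version of the Stone--Weierstrass theorem, for every $\varepsilon>0$ there is a lattice term which differs from $\Phi$ by at most $\varepsilon\sum|t_i|$.
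  Therefore
  \begin{gather*}
    \|\tau(\sigma(x_1),\ldots,\sigma(x_n))\|_{X_J^{(p)}}=\|\Phi(x_1,\ldots,x_n)\|_{X_J}^{1/p}
  \end{gather*}
  is a uniform limit of formulae of $X_J$.
  By induction, the same holds for the pull-back by $\sigma$ of every formula of $X_J^{(p)}$.
  Hence $X_J^{(p)}$ is NIP as well.
\end{proof}

\begin{cor}
  \label{cor:Main}
  For every $\varepsilon>0$ there is an infinite-dimensional super-reflexive Banach space $Y$ with a $1$-unconditional basis, such that:
  \begin{enumerate}
  \item The complete theory of $Y$ is NIP, both as a Banach space and as a Banach lattice.
  \item No subspace of $Y$ is isomorphic to $c_0$ or to $\ell_p$, $1\leq p<\infty$.
  \item For all $x,y\in Y$: $\|x+y\|^2+\|x-y\|^2\leq2(1+\varepsilon)(\|x\|^2+\|y\|^2)$.
  \end{enumerate}
\end{cor}
\begin{proof}
  Take $J$ as in Theorem~\ref{thm:Main}, with $5/J_1\leq\varepsilon$, and let $Y=X_J^{(2)}$.
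  This gives the first item, and the second is Proposition~\ref{prp:NoClassical}.
  By Lemma~\ref{lem:Estimates}(ii):
  \begin{align*}
    \lambda_1\bigl((x+y)^2\bigr)+\lambda_1\bigl((x-y)^2\bigr)
    &\leq(1+5/J_1)\,\lambda_1(2x^2+2y^2)\\
    &\leq2(1+5/J_1)\bigl(\lambda_1(x^2)+\lambda_1(y^2)\bigr).
  \end{align*}
  This gives the third item.
  Since $1+5/J_1<2$, it also shows that $Y$ and all its ultrapowers are uniformly non-square, and therefore reflexive \cite{James}.
\end{proof}

Our sequence $J$ is obtained by a compactness argument, which gives no estimate on its rate of growth.
In particular we do not know the answer to the following.

\begin{qst}
  Does Tsirelson's space itself admit an equivalent norm whose complete theory is NIP?
\end{qst}

\begin{thebibliography}{BBHU08}

\bibitem[Ben09]{BenYaacov}
I.~Ben~Yaacov, \emph{Continuous and random Vapnik-Chervonenkis classes}, Israel J. Math. \textbf{173} (2009), 309--333.

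\bibitem[BBH11]{BBH}
I.~Ben~Yaacov, A.~Berenstein and C.~W. Henson, \emph{Model-theoretic independence in the Banach lattices $L_p(\mu)$}, Israel J. Math. \textbf{183} (2011), 285--320.

\bibitem[BBHU08]{BBHU}
I.~Ben~Yaacov, A.~Berenstein, C.~W. Henson and A.~Usvyatsov, \emph{Model theory for metric structures}, Model theory with applications to algebra and analysis, Vol.~2, London Math. Soc. Lecture Note Ser., vol.~350, Cambridge Univ. Press, 2008, pp.~315--427.

\bibitem[FJ74]{FigielJohnson}
T.~Figiel and W.~B. Johnson, \emph{A uniformly convex Banach space which contains no $\ell_p$}, Compositio Math. \textbf{29} (1974), 179--190.

\bibitem[Gow09]{Gowers}
W.~T. Gowers, \emph{Must an ``explicitly defined'' Banach space contain $c_0$ or $\ell_p$?}, Gowers's Weblog, 2009.

\bibitem[Iov26]{Iovino}
J.~Iovino, \emph{Two games, two dichotomies: stability and independence in Banach spaces}, arXiv:2612.14133.

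\bibitem[Jam64]{James}
R.~C. James, \emph{Uniformly non-square Banach spaces}, Ann. of Math. (2) \textbf{80} (1964), 542--550.

\bibitem[Joh76]{Johnson}
W.~B. Johnson, \emph{A reflexive Banach space which is not sufficiently Euclidean}, Studia Math. \textbf{55} (1976), 201--205.

\bibitem[KPi18]{KhanakiPillay}
K.~Khanaki and A.~Pillay, \emph{Remarks on the NIP in a model}, Math. Log. Q. \textbf{64} (2018), 429--434.

\bibitem[KPo26]{KhanakiPoitevin}
K.~Khanaki and P.~Poitevin, \emph{Separable models of an NIP Banach space theory}, arXiv:2611.33260.

\bibitem[KM81]{KrivineMaurey}
J.-L. Krivine and B.~Maurey, \emph{Espaces de Banach stables}, Israel J. Math. \textbf{39} (1981), 273--295.

\bibitem[Lac74]{Lacey}
H.~E. Lacey, \emph{The isometric theory of classical Banach spaces}, Springer, 1974.

\bibitem[LT]{LT}
J.~Lindenstrauss and L.~Tzafriri, \emph{Classical Banach spaces I, II}, Springer, 1977, 1979.

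\bibitem[Ode83]{Odell}
E.~Odell, \emph{On the types in Tsirelson's space}, Texas Functional Analysis Seminar 1982--1983, Longhorn Notes, Univ. Texas, 1983.

\bibitem[OTW97]{OTW}
E.~Odell, N.~Tomczak-Jaegermann and R.~Wagner, \emph{Proximity to $\ell_1$ and distortion in asymptotic $\ell_1$ spaces}, J. Funct. Anal. \textbf{150} (1997), 101--145.

\bibitem[Poi26]{Poitevin}
P.~Poitevin, \emph{The norm formula in a Banach space and in its complete theory}, arXiv:2611.15930.

\bibitem[Tsi74]{Tsirelson}
B.~S. Tsirelson, \emph{Not every Banach space contains an imbedding of $\ell_p$ or $c_0$}, Funct. Anal. Appl. \textbf{8} (1974), 138--141.

\end{thebibliography}

\end{document}
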